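\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\pen}{pen}
\DeclareMathOperator{\mmse}{mmse}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{arg\,min}

\begin{document}

\title{Adaptive Minimax Estimation by Convex Penalization,\\
for Every Convex Parameter Space\\ and Every Design}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
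We estimate the mean of a Gaussian vector by least squares with a convex
penalty, and ask how much is lost by insisting on convexity. Familiar
convex methods can lose a great deal: constrained least squares misses the
minimax rate on some convex sets, and the Lasso misses it on some
correlated designs. We show that in both settings a better convex penalty
removes the loss.

For every closed convex parameter space there is a convex penalty whose
estimator is minimax up to a universal constant. A single penalty does
this simultaneously for any countable family of such spaces, at the usual
logarithmic price for choosing among them.

For every design matrix with $p$ columns there is a seminorm on the
coefficients whose estimator predicts as well as the best $k$-term model,
up to $2\sigma^2k\log(p/k)(1+o(1))$, for all $k=o(p)$ at once. No
condition is placed on the design, and the constant $2$ cannot be lowered.

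The penalties are built from optimal transport of Gaussian measure. For
independent coordinates the construction returns the quantile boundary of
False Discovery Rate thresholding. We do not claim that the general
penalties can be computed quickly. We also exhibit a nonconvex cone on
which every convex penalty loses a factor of the order of the dimension.
\end{abstract}

\medskip
\noindent\textbf{Short Title} {\sc Minimax Convex Penalties}

\section{Introduction}

Many estimators for high-dimensional problems minimize a sum of squares
plus a penalty. The penalties with the most general guarantees count
parameters, and so are not convex. The penalties in everyday use are
convex, and their guarantees come with conditions on the design or on the
parameter space. One may suspect that such conditions are the price of
convexity.

\citet{abdj}, henceforth ABDJ, set out from the problem of model selection
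in the linear model and solved it for orthogonal predictors. They showed
that a penalty built from the False Discovery Rate (FDR) boundary adapts
to unknown sparsity and attains the exact asymptotic minimax risk. The
same boundary was later turned into a convex penalty. Here we show that
this convex penalty is one case of a general construction, which applies
to every design and to every convex parameter space.

\subsection{Penalized Least Squares}

We observe
\begin{equation}\label{eq:model}
 y=\mu+\sigma z,\qquad z\sim N(0,I_n),
\end{equation}
with $\sigma$ known. A \emph{convex penalty} is a convex, lower
semicontinuous function $g:\R^n\to(-\infty,\infty]$ that is finite
somewhere. It defines the estimator
\begin{equation}\label{eq:est}
 \hat\mu_g=\argmin_{x\in\R^n}\ \tfrac12\|y-x\|^2+g(x).
\end{equation}
Ridge regression, the Lasso, total variation denoising and least squares
under a convex constraint all have this form. The benchmark for a
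parameter space $\Theta\subset\R^n$ is the minimax risk
\[
 R(\Theta)=\inf_{\hat\mu}\ \sup_{\mu\in\Theta}E_\mu\|\hat\mu-\mu\|^2,
\]
where the infimum is over \emph{all} estimators.

\subsection{Convex Parameter Spaces}

When $\Theta$ is convex, the obvious choice of $g$ is zero on $\Theta$ and
infinite elsewhere. This gives constrained least squares, which can miss
the minimax risk by a power of the dimension \citep{bm93,chatterjee}. The
failure occurs in natural problems, such as convex regression in five or
more variables \citep{kggs}.

Remedies are known for particular spaces. Quadratic penalties are nearly
minimax on orthosymmetric, quadratically convex sets \citep{dlm}, and soft
thresholding handles $\ell_\alpha$ balls \citep{dj94}. For a general
convex set, \citet{neykov} determined the order of $R(\Theta)$ and
attained it with an estimator that descends through a sequence of packings
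of $\Theta$. Adaptation over families of general spaces is obtained by
tournaments of tests \citep{birge} or by aggregation \citep{nemirovski}.
These general procedures are not of the form \eqref{eq:est}. To our
knowledge it was not known whether some estimator of that form always
attains the minimax rate.

\subsection{Adapting to Unknown Sparsity}

Now let $X$ be an $n\times p$ design matrix, and suppose that $\mu$ is
close to $X\beta$ for some $\beta$ with $k$ nonzero entries. For
orthonormal columns and $k=o(p)$, the minimax risk is asymptotic to
$2\sigma^2k\log(p/k)$ \citep{djhs}. ABDJ attain this, without knowing $k$,
using the boundary
\begin{equation}\label{eq:fdr}
 t_k=\tilde\Phi^{-1}(qk/2p),\qquad \tilde\Phi=1-\Phi .
\end{equation}
SLOPE \citep{slope} uses the same boundary in the convex penalty
$\sigma\sum_kt_k|\beta|_{(k)}$. It attains the sharp constant for
orthogonal designs and for designs with independent Gaussian entries
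\citep{sucandes}. It attains the rate under a restricted eigenvalue
condition \citep{blt}.

For arbitrary $X$, the rate $k\log(ep/k)$ is attained by penalized subset
selection \citep{bm01} and by exponential weighting \citep{lb,rt}. The
known results for convex penalties point the other way. There are designs
on which all coordinatewise penalties in a broad class have a slow rate
\citep{zwj17}. There are covariances for which no change of basis rescues
the Lasso \citep{kkmr21}. Every convex penalty incurs a bias on large
signals, governed by its own compatibility constant \citep{bellec}.

\subsection{The FDR Boundary as a Transport Map}\label{sec:heur}

Here is the idea behind our construction; take $\sigma=1$. The estimator
\eqref{eq:est} recovers $\mu$ exactly when the noise $z$ falls in the
subdifferential $\partial g(\mu)$. In general its error is at most the
distance from $z$ to that set. So we want $\partial g(\mu)$ to have large
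Gaussian measure at every plausible $\mu$.

Subdifferentials at different points have disjoint interiors, so the
plausible means must share the Gaussian measure among them. Optimal
transport lets us prescribe the shares. Given a prior on finitely many
points, there is a convex $g$ such that the Gaussian measure of
$\partial g(\mu)$ equals the prior probability of $\mu$. We call it the
\emph{transport penalty} of the prior.

Suppose for example that the coordinates of $\mu$ are independent, with a
common symmetric law, and put $F(u)=P(|\mu_1|>u)$. On the convex hull of
the support, the transport penalty is
\[
 g(x)=\sum_{i=1}^n\int_0^{|x_i|}\tilde\Phi^{-1}\bigl(F(u)/2\bigr)\,du .
\]
At a height exceeded by $k$ of the $n$ coordinates, on average, the slope
is $\tilde\Phi^{-1}(k/2n)$. This is the boundary \eqref{eq:fdr} with $p=n$
and $q=1$. The Gaussian quantiles in FDR thresholding are thus a
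one-dimensional transport map. Quantiles have no obvious analogue for
correlated predictors or general convex sets, but transport maps do.

\subsection{Main Results}

\begin{theorem}\label{th:convex}
Let $\Theta_1,\Theta_2,\dots$ be a finite or countable family of nonempty
closed convex subsets of $\R^n$, and let $\sum_me^{-L_m}\le1$. There is a
convex penalty $g$ such that, for every $\mu\in\R^n$,
\begin{equation}\label{eq:main}
 E_\mu\|\hat\mu_g-\mu\|^2\le
 \inf_m\bigl\{2\dist^2(\mu,\Theta_m)+100\,R(\Theta_m)+56\,\sigma^2L_m\bigr\}.
\end{equation}
In particular, for every closed convex set $\Theta$ there is a convex
penalty with
\[
 \sup_{\mu\in\Theta}E_\mu\|\hat\mu_g-\mu\|^2\le100\,R(\Theta).
\]
\end{theorem}

No boundedness, symmetry or entropy condition is assumed. We have not
tried to optimize the numerical constants. For sparse regression we obtain
the exact leading constant. Put $\pen(0)=3$ and, for $1\le k\le p$,
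\[
 \pen(k)=2k\log(p/k)+14k\sqrt{\log(ep/k)}+3 .
\]

\begin{theorem}\label{th:design}
For every $n\times p$ matrix $X$ there is a seminorm $\|\cdot\|_X$ on
$\R^p$ with the following property. For every $\sigma>0$ and every
$\mu\in\R^n$, any
\[
 \hat\beta\in\argmin_\beta\ \tfrac12\|y-X\beta\|^2+\sigma\|\beta\|_X
\]
satisfies
\begin{equation}\label{eq:design}
 E_\mu\|X\hat\beta-\mu\|^2\le
 \inf_{\beta\in\R^p}\bigl\{\|X\beta-\mu\|^2+\sigma^2\pen(\|\beta\|_0)\bigr\}.
\end{equation}
\end{theorem}

As $p/k\to\infty$ we have $\pen(k)\sim2k\log(p/k)$. This is the minimax
risk for an orthonormal design, so the constant $2$ is best possible. The
right side of \eqref{eq:design} is, to first order, the `theoretical
complexity' of ABDJ, now for an arbitrary design. The seminorm depends on
$X$ alone.

Some hypothesis on the parameter spaces is needed in
Theorem~\ref{th:convex}.

\begin{proposition}\label{prop:cone}
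Let $\sigma=1$, and let $\Theta$ be the cone of all $\mu\in\R^n$ such
that, for some $t\ge0$, $|\mu_i|=t2^i$ for every $i$. Then
$R(\Theta)\le20$, while for every convex penalty $g$,
\[
 \sup_{\mu\in\Theta}E_\mu\|\hat\mu_g-\mu\|^2\ge n/2 .
\]
\end{proposition}

So `convex' cannot be weakened to `star-shaped'. Also, this cone is a
union of $2^{n-1}$ lines, and the term $\sigma^2L_m$ in \eqref{eq:main} is
of the right order for it.

\subsection{Interpretations}

\subsubsection{Consequences}

\begin{description}
\item{(i)} Wherever constrained least squares on a convex set has a
suboptimal rate, adding a suitable convex penalty repairs it.

\item{(ii)} The size of the parameter space need not be known. Let
$\Theta$ be closed and convex with $0\in\Theta$. Apply
Theorem~\ref{th:convex} to the sets $2^j\Theta$, $j\in\mathbb Z$, with
$L_j=\log\{3(1+|j|)^2\}$. Since $R(2t\Theta)\le4R(t\Theta)$, one penalty
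has risk at most $400R(t\Theta)+C\sigma^2\log(2+|\log t|)$ on $t\Theta$,
for all $t>0$. Taking $\Theta$ to be the image under $X$ of the $\ell_1$
ball gives, up to this additive term, the minimax rate \emph{for that
particular design} at every radius.

\item{(iii)} The noise may be dependent or non-Gaussian. We prove
\eqref{eq:main} and \eqref{eq:design}, with the same penalties and the
same right sides, whenever the law of $z$ is dominated by $N(0,I_n)$ in
the convex order. This includes $N(0,\Sigma)$ for every
$\Sigma\preceq I_n$, with $\Sigma$ unknown.

\item{(iv)} The estimators are $1$-Lipschitz functions of $y$. Hence, if
$B$ denotes either risk bound, Gaussian concentration shows that under
\eqref{eq:model} the error norm exceeds $\sqrt B+\sigma\sqrt{2x}$ with
probability at most $e^{-x}$.
\end{description}

\subsubsection{What is not claimed}

Our theorems assert that good convex penalties exist. They give no fast
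way to evaluate them, and a convex function can be hard to compute. There
is evidence that polynomial-time methods cannot attain \eqref{eq:design}
for all designs \citep{zwj14,bdt,kkmr24}. Theorem~\ref{th:design} shows
that this difficulty is not a statistical limitation of convex penalties.

The loss is squared error throughout. We do not assert that $\hat\beta$ is
sparse, or that it controls the FDR. Nor do we assert that convexity is
free at the level of constants: \citet{cm} exhibit a gap between convex
penalties and Bayes estimators when sparsity is proportional to dimension.

\subsubsection{Origins of the tools}

The distance from the noise to a subdifferential is a standard measure of
the risk of a convex estimator \citep{cj,oh,bt}. Earlier work evaluates it
for given penalties; we choose the penalty to make it small. Wasserstein
geometry was used by \citet{celentano} to analyze symmetric penalties.

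Section~\ref{sec:convex} projects a prior onto the random vectors
dominated by a Gaussian. Such projections in the convex order are studied
by \citet{acj} and \citet{gj}. \citet{zadik} relates couplings with a
Gaussian vector to Bayes risks through the identity of \citet{gsv}, which
we also use. The midpoint device in Section~\ref{sec:aux} is an
information-theoretic version of a covering argument of \citet{rz}.

\subsection{Take-Away Messages}

\begin{description}
\item{TAM 1.} Over convex parameter spaces, and for sparse prediction with
any design, restricting to convex penalties costs at most a constant
factor in risk.
\item{TAM 2.} The FDR boundary is a transport map, and in that form it
extends beyond orthogonal designs.
\end{description}

\subsection{Contents}

Sections~\ref{sec:prox} and~\ref{sec:transport} review convex penalized
estimators and define the transport penalty. Section~\ref{sec:overview}
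reduces the upper bounds to two statements about finitely supported
priors. These are proved in Sections~\ref{sec:affine}
and~\ref{sec:convex}, the second of which contains the main argument.
Section~\ref{sec:lower} proves Proposition~\ref{prop:cone}. The published
facts about Gaussian measure that we use are stated in
Section~\ref{sec:gauss}, as (G1)--(G3).

\section{Convex Penalized Estimators}\label{sec:prox}

By rescaling, we take $\sigma=1$ unless stated otherwise. Write $\gamma$
for standard Gaussian measure and $Z$ for a vector with law $\gamma$. Let
$\cQ$ be the set of laws of random vectors $z$ such that
$E\varphi(z)\le E\varphi(Z)$ for all convex $\varphi:\R^n\to\R$. It
contains $\gamma$ and the point mass $\delta_0$. The risk of an estimator
$f$ is
\[
 \rho(f;\mu,Q)=E\|f(\mu+z)-\mu\|^2,\qquad z\sim Q\in\cQ .
\]

Let $f_g$ be the map $y\mapsto\hat\mu_g$, and let $\cP$ be the set of all
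such maps. The value $f_g(y)$ is characterized by
$y-f_g(y)\in\partial g(f_g(y))$. By a theorem of
\citet[Section 10]{moreau}, a map belongs to $\cP$ if and only if it is
$1$-Lipschitz and is the gradient of a convex function. Hence $\cP$ is
convex, and is closed under locally uniform limits.

\subsection{The Basic Inequality}

Define
\[
 D_g(\nu)=E\dist^2\bigl(Z,\partial g(\nu)\bigr),
\]
with $D_g(\nu)=\infty$ if $\partial g(\nu)$ is empty. The following bound
is standard.

\begin{lemma}\label{lem:basic}
For all $\mu,\nu\in\R^n$ and $Q\in\cQ$,
\[
 \rho(f_g;\mu,Q)\le\|\mu-\nu\|^2+D_g(\nu).
\]
\end{lemma}

\begin{proof}
Let $\hat\mu=f_g(\mu+z)$ and $s\in\partial g(\nu)$. Monotonicity of
$\partial g$ gives $\ip{\mu+z-\hat\mu-s}{\hat\mu-\nu}\ge0$. Also
\[
 2\ip{\mu-\hat\mu}{\hat\mu-\nu}
 =\|\mu-\nu\|^2-\|\hat\mu-\mu\|^2-\|\hat\mu-\nu\|^2 .
\]
Therefore
\[
 \|\hat\mu-\mu\|^2\le\|\mu-\nu\|^2-\|\hat\mu-\nu\|^2+2\ip{z-s}{\hat\mu-\nu}
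 \le\|\mu-\nu\|^2+\|z-s\|^2 .
\]
Minimize over $s$ and take expectations. The squared distance to a convex
set is a convex function, so replacing $z$ by $Z$ can only increase the
bound.
\end{proof}

\subsection{From Priors to All Means}

\begin{lemma}\label{lem:minimax}
Let $B:\R^n\to[0,\infty)$. Suppose that for every finitely supported prior
on pairs $(\mu,Q)\in\R^n\times\cQ$ and every $\epsilon>0$, some $f\in\cP$
satisfies
\[
 E\rho(f;\mu,Q)\le EB(\mu)+\epsilon ,
\]
the expectations being over the prior. Then some $f\in\cP$ satisfies
$\rho(f;\mu,Q)\le B(\mu)$ for all $(\mu,Q)$.
\end{lemma}

\begin{proof}
Let $F$ be a finite set of pairs that contains $(0,\delta_0)$, and let
$0<\epsilon\le1$. Put
\[
 \cP_{F,\epsilon}=\{f\in\cP:\rho(f;\mu,Q)\le B(\mu)+\epsilon
 \text{ for all }(\mu,Q)\in F\}.
\]
Consider the vectors in $\R^F$ that dominate
$(\rho(f;\mu,Q)-B(\mu))_{(\mu,Q)\in F}$ coordinatewise for some $f\in\cP$.
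They form a convex set, since $\cP$ is convex and the risk is convex in
$f$. If $\cP_{F,\epsilon}$ were empty, this set would miss the orthant
$(-\infty,\epsilon)^F$. A separating hyperplane would then give a prior on
$F$ with $E\rho(f;\mu,Q)\ge EB(\mu)+\epsilon$ for all $f\in\cP$, contrary
to the hypothesis. So $\cP_{F,\epsilon}$ is nonempty.

Its members are $1$-Lipschitz and satisfy $\|f(0)\|^2\le B(0)+1$. By the
Arzel\`a--Ascoli theorem and Fatou's lemma, it is compact under locally
uniform convergence. The sets $\cP_{F,\epsilon}$ have the finite
intersection property, so they have a common member.
\end{proof}

\section{The Transport Penalty}\label{sec:transport}

Let $U$ be a random index with finitely many values, each of positive
probability. Let $\nu=\nu(U)\in\R^n$, and let $\cA$ be the set of values
of $\nu$. A \emph{coupling} is a joint law for $U$ and $Z\sim\gamma$. It
is \emph{optimal for $\nu$} if it maximizes $E\ip Z\nu$.

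\subsection{Definition and Cells}

Optimal couplings exist, and we fix one. By Kantorovich duality
\citep[Chapters 1--2]{villani}, there are numbers $c(x)$, $x\in\cA$, such
that $Z\in K(\nu)$ almost surely, where
\[
 K(x)=\{s:\ \ip sx-c(x)\ge\ip s{x'}-c(x')\ \text{ for all }x'\in\cA\}.
\]
Put $G(s)=\max_{x\in\cA}\{\ip sx-c(x)\}$. The \emph{transport penalty} is
the convex conjugate
\[
 g(x)=\sup_s\{\ip sx-G(s)\}.
\]
We use three properties.

\begin{description}
\item{(T1)} $K(x)\subset\partial g(x)$. Indeed $s\in K(x)$ implies
$x\in\partial G(s)$.

\item{(T2)} Given $\nu=x$, the law of $Z$ is $\gamma$ conditioned on the
convex set $K(x)$. Indeed two distinct cells meet within a hyperplane, so
the events $\{\nu=x\}$ and $\{Z\in K(x)\}$ agree almost surely.

\item{(T3)} Let $J=J(U)$ be a label, with $w_m=P(J=m)>0$. Let $\cA_m$ be
the set of values taken by $\nu$ on $\{J=m\}$. For $x\in\cA_m$ define
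$K_m(x)$ like $K(x)$, but with $x'$ ranging over $\cA_m$ only. These cells
partition $\R^n$ up to null sets. Given $J=m$, we have $Z\in K_m(\nu)$
almost surely, and the law of $Z$ has density at most $1/w_m$ with respect
to $\gamma$.
\end{description}

\subsection{A Bound Through Cell Centers}

\begin{lemma}\label{lem:cell}
The transport penalty satisfies $ED_g(\nu)\le2E\|E[Z\mid\nu]\|^2$.
\end{lemma}

\begin{proof}
Fix $x\in\cA$. Let $\bar z(x)$ be the mean of $Z$ given $\nu=x$, and
$V(x)$ the trace of its covariance matrix. By (T2) and (G2), this
conditional law is the image of $\gamma$ under a map $T$ whose Jacobian is
symmetric with eigenvalues in $[0,1]$. Let $Z'\sim\gamma$. The Gaussian
Poincar\'e inequality and integration by parts give
\[
 V(x)\le E\|\nabla T(Z')\|_F^2\le E\tr\nabla T(Z')=E\ip{Z'}{T(Z')} .
\]
By (T1), $T(Z')\in\partial g(x)$. Hence
\[
 D_g(x)\le E\|Z'-T(Z')\|^2
 \le n-2V(x)+V(x)+\|\bar z(x)\|^2 .
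\]
Average over $x$, and use $EV(\nu)+E\|\bar z(\nu)\|^2=E\|Z\|^2=n$.
\end{proof}

\section{Adaptive Minimaxity of Convex Penalties}\label{sec:overview}

This section states the two bounds on which everything rests, and deduces
the oracle inequalities from them.

\subsection{General Assumptions}

We have closed convex sets $\Theta_m$ and weights with
$\sum_me^{-L_m}\le1$. As above, $U$ is a finite random index, $J=J(U)$ is
a label, and $w_m=P(J=m)$. Sums over $m$ involving $w_m$ are restricted to
$w_m>0$. The entropy of the label satisfies
\begin{equation}\label{eq:gibbs}
 H(J)=\sum_mw_m\log(1/w_m)\le EL_J .
\end{equation}
We write $R_m=R(\Theta_m)$, and $\Pi_m$ for the Euclidean projection onto
$\Theta_m$.

\subsection{Two Bounds for Priors}

For affine models the transport penalty can be used as it stands. If
$\Theta_m$ is affine of dimension $d_m$, put
\[
 r_m=2L_m+2\sqrt{2d_mL_m}+3d_m+1 .
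\]

\begin{proposition}\label{prop:affine}
Suppose that the $\Theta_m$ are affine, and that $\nu=\nu(U)\in\Theta_J$.
Then the transport penalty of $\nu$ satisfies $ED_g(\nu)\le Er_J$.
\end{proposition}

A convex model may extend slightly in a great many directions, which the
estimator should ignore. So we shrink the prior before transporting it.

\begin{proposition}\label{prop:convex}
Suppose that $a=a(U)\in\Theta_J$. There is $\nu=\nu(U)$, with transport
penalty $g$, such that $S=E\|a-\nu\|^2$ satisfies
\[
 ED_g(\nu)\le2S\qquad\text{and}\qquad S\le25\,ER_J+14\,H(J).
\]
\end{proposition}

\subsection{Proof of Theorem \ref{th:convex}}

Let $B(\mu)$ be the right side of \eqref{eq:main}. Take a finitely
supported prior on pairs $(\mu,Q)$, and let $U$ index its atoms. For each
atom choose a label $J$ that attains the infimum in \eqref{eq:main} to
within $\epsilon$, and put $a=\Pi_J\mu$. Let $\nu$ and $g$ be given by
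Proposition~\ref{prop:convex}. By Lemma~\ref{lem:basic} and
\eqref{eq:gibbs},
\begin{align*}
 E\rho(f_g;\mu,Q)&\le E\|\mu-\nu\|^2+ED_g(\nu)
 \le2E\|\mu-a\|^2+4S\\
 &\le E\{2\dist^2(\mu,\Theta_J)+100R_J+56L_J\}\le EB(\mu)+\epsilon .
\end{align*}
Lemma~\ref{lem:minimax} completes the proof. \qed

\subsection{Affine Models}

The same argument, with $\nu=\Pi_J\mu$ and Proposition~\ref{prop:affine}
in place of Proposition~\ref{prop:convex}, proves the following.

\begin{theorem}\label{th:affine}
If the $\Theta_m$ are affine, there is a convex penalty $g$ such that, for
all $\mu\in\R^n$ and $Q\in\cQ$,
\[
 \rho(f_g;\mu,Q)\le\inf_m\{\dist^2(\mu,\Theta_m)+r_m\}.
\]
\end{theorem}

\section{Affine Models and Sparse Regression}\label{sec:affine}

\subsection{Proof of Proposition \ref{prop:affine}}

Condition on $J=m$. Write $d=d_m$ and $\ell_m=\log(1/w_m)$. Let $V$ be the
linear space parallel to $\Theta_m$, and split $Z=Z_1+Z_2$ with $Z_1\in V$
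and $Z_2\in V^\perp$. Differences of points of $\cA_m$ lie in $V$, so
whether $Z\in K_m(x)$ depends only on $Z_1$. By (T3), $\nu$ is therefore
almost surely a function $x(Z_1)$.

Let $Q_1$ be the law of $Z_1$, and $Q_u$ the law of $Z_2$ given $Z_1=u$.
Let $\gamma_1$ and $\gamma_2$ be the standard Gaussian measures on $V$ and
$V^\perp$. Put
\[
 h_1=\KL(Q_1\|\gamma_1),\qquad h_2=\int\KL(Q_u\|\gamma_2)\,dQ_1(u).
\]
The density bound in (T3) and the chain rule give $h_1+h_2\le\ell_m$.

By (T1), for almost every $u$ the law $Q_u$ is carried by points $v$ with
$u+v\in\partial g(x(u))$. Couple $v\sim Q_u$ optimally with
$Z_2'\sim\gamma_2$, and take $Z_1'\sim\gamma_1$ independent of both. Then
$Z_1'+Z_2'\sim\gamma$, and (G1) gives
\[
 D_g(x(u))\le E\|Z_1'-u\|^2+E\|Z_2'-v\|^2
 \le d+\|u\|^2+2\KL(Q_u\|\gamma_2).
\]
Also by (G1), $\int\|u\|^2dQ_1\le(\sqrt d+\sqrt{2h_1})^2$. Hence
\[
 E[D_g(\nu)\mid J=m]\le d+(\sqrt d+\sqrt{2h_1})^2+2h_2
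 \le2\ell_m+2\sqrt{2d\ell_m}+2d .
\]

It remains to replace $\ell_m$ by $L_m$. Put $\Delta_m=(\ell_m-L_m)_+$.
Then
\[
 2\sqrt{2d\ell_m}\le2\sqrt{2dL_m}+2\sqrt{2d\Delta_m}
 \le2\sqrt{2dL_m}+d+2\Delta_m .
\]
Since $w\log(\pi/w)\le\pi/e$ for all $w,\pi>0$, we have
$\sum_mw_m\Delta_m\le1/e$. Average over $m$, and use \eqref{eq:gibbs} and
$2/e<1$. \qed

\subsection{Proof of Theorem \ref{th:design}}

We work in the column space $\mathcal X$ of $X$. For each set of $k$
columns take its span as a model, with weight
$L=\log\{(k+1)(k+2)\binom pk\}$. These weights satisfy $\sum e^{-L}\le1$.

For $k\ge1$ put $\Lambda=\log(ep/k)\ge1$. Then $L\le k(\Lambda+2)\le
3k\Lambda$, and the dimension of the model is at most $k$. Its value of
$r_m$ is therefore at most
\[
 2k\log(p/k)+9k+2k\sqrt{6\Lambda}+1\le\pen(k).
\]
For $k=0$ the value is $2\log2+1\le\pen(0)$. Theorem~\ref{th:affine} gives
a map $f\in\cP$ on $\mathcal X$ with
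\begin{equation}\label{eq:conebound}
 \rho(f;X\beta,\gamma)\le\pen(\|\beta\|_0)\qquad\text{for all }\beta .
\end{equation}
Replace $f(y)$ by $\{f(y)-f(-y)\}/2$. This map is in $\cP$ and still
satisfies \eqref{eq:conebound}, by convexity of the risk. So we may assume
that $f$ is odd.

We now pass to a homogeneous penalty. Let $C$ be the closed convex hull of
the residuals $\{y-f(y):y\in\mathcal X\}$. It is symmetric. Let
$N(x)=\sup_{s\in C}\ip sx$. We claim that
\begin{equation}\label{eq:DN}
 D_N(X\beta)\le\pen(\|\beta\|_0)\qquad\text{for all }\beta .
\end{equation}

Put $\nu=X\beta$, and for $t=1,2,\dots$ put
$\delta_t(z)=f(t\nu+z)-t\nu$. Fix $z$ with
$\liminf_t\|\delta_t(z)\|<\infty$. Choose a subsequence that attains this
lower limit and along which $\delta_t(z)$ converges, to $\delta$ say. The
residual at $t\nu+z$ is $z-\delta_t(z)$, so $s=z-\delta\in C$. For any
other residual $s'=y'-f(y')$, monotonicity of the subdifferential gives
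\[
 \ip{z-\delta_t(z)-s'}{\,t\nu+\delta_t(z)-f(y')}\ge0 .
\]
Divide by $t$ and pass to the limit to get $\ip{s-s'}\nu\ge0$. Thus $s$
maximizes $\ip\cdot\nu$ over $C$, which means that $s\in\partial N(\nu)$.
We have shown that
\[
 \dist(z,\partial N(\nu))\le\liminf_t\|\delta_t(z)\| .
\]
Fatou's lemma and \eqref{eq:conebound}, applied to $t\beta$, now give
\eqref{eq:DN}.

In particular $\partial N(\nu)$ is nonempty for every $\nu\in\mathcal X$.
So $N$ is finite, and is a seminorm. Define $\|\beta\|_X=N(X\beta)$. Then
$X\hat\beta=f_{\sigma N}(Py)$, where $P$ is the orthogonal projection onto
$\mathcal X$. Since $\partial(\sigma N)=\sigma\,\partial N$,
Lemma~\ref{lem:basic} in $\mathcal X$, rescaled to noise level $\sigma$,
gives
\[
 E\|X\hat\beta-P\mu\|^2\le\|X\beta-P\mu\|^2+\sigma^2\pen(\|\beta\|_0)
\]
for every $\beta$ and every noise law in $\cQ$. Add $\|\mu-P\mu\|^2$ to
both sides. \qed

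\subsection{The Orthogonal Case}

We check that \eqref{eq:design} is sharp on the sparsity classes of ABDJ.
Let $X=I_n$ and $\delta,\theta\in(0,1]$. We have
$14\sqrt\Lambda\le2\delta\Lambda+25/\delta$ and
$k\log(en/k)\le k\log(1/\theta)+\theta n$. Hence
\[
 \pen(k)\le k\lambda^2+4\theta n+3,\qquad
 \lambda^2=2(1+\delta)\log(1/\theta)+25/\delta ,
\]
and the risk is at most $\sum_i\min(\mu_i^2,\lambda^2)+4\theta n+3$.

Let $0<\alpha<2$, and take $\theta=\eta^\alpha$ with $\eta\to0$ and
$n\eta^\alpha\ge1$. On the ball $n^{-1}\sum|\mu_i|^\alpha\le\eta^\alpha$,
the sum is at most $n\eta^\alpha\lambda^{2-\alpha}$. On the weak ball
$|\mu|_{(l)}\le\eta(n/l)^{1/\alpha}$, comparison with an integral gives
$2/(2-\alpha)$ times this amount. Letting $\delta\to0$ slowly, we recover
the asymptotic minimax risks for squared error listed in Section~3 of
ABDJ.

\section{Convex Models: Proof of Proposition \ref{prop:convex}}
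\label{sec:convex}

The proof has three steps. We remove from $a$ the nearest conditional
expectation of a Gaussian vector, and call the remainder $\nu$. We show
that $\nu$ stays close to $\Theta_J$, so that the part removed is nearly a
difference of two points of $\Theta_J$. We then show that such a
difference can be estimated from an observation that carries little
information. A conditional expectation of a Gaussian vector can be
estimated in this way only if it is small.

\subsection{Shrinking the Prior}

The $\R^n$-valued functions of $U$ form a finite-dimensional Euclidean
space, with inner product $E\ip x{x'}$. Let $\cK$ be the set of functions
$E[Z\mid U]$ obtained as the coupling of $Z$ with $U$ varies.

This set is convex and compact. Indeed a coupling is specified by
functions $p_u(s)=P(U=u\mid Z=s)$, subject to $p_u\ge0$, $\sum_up_u=1$ and
$\int p_u\,d\gamma=P(U=u)$. These constraints define a weakly compact
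convex set in a product of spaces $L^2(\gamma)$. The value
$E[Z\mid U=u]=\int s\,p_u(s)\,d\gamma(s)/P(U=u)$ is a continuous linear
function of $p_u$.

Let $\xi$ be the point of $\cK$ nearest to $a$, and put
\[
 \nu=a-\xi,\qquad S=E\|\xi\|^2 .
\]
Fix, for the rest of the section, a coupling with
\begin{equation}\label{eq:xi}
 \xi=E[Z\mid U].
\end{equation}
Because $\xi$ is the nearest point, $E\ip\nu{\xi'-\xi}\le0$ for all
$\xi'\in\cK$. This says that our coupling is optimal for $\nu$, so
Section~\ref{sec:transport} applies to it. By Lemma~\ref{lem:cell} and
Jensen's inequality,
\[
 ED_g(\nu)\le2E\|E[\xi\mid\nu]\|^2\le2S .
\]
This is the first assertion of the proposition. It remains to bound $S$.

\subsection{The Shrunken Prior Stays Near Its Model}

Put
\[
 b=\Pi_J\nu,\qquad e=\nu-b,\qquad v=a-b,\qquad\text{so that}\quad\xi=v-e .
\]
Since $a\in\Theta_J$ and $b$ is the projection of $\nu$, we have
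$\ip ve\le0$. It follows that
\begin{equation}\label{eq:obtuse}
 \ip\xi e\le-\|e\|^2\qquad\text{and}\qquad\|v\|^2\le\|\xi\|^2 .
\end{equation}

\begin{lemma}\label{lem:drift}
$E\|e\|^2\le2H(J)$.
\end{lemma}

\begin{proof}
Fix $m$, and write $e_m(x)=x-\Pi_mx$. Since $\Pi_m$ is $1$-Lipschitz,
\begin{equation}\label{eq:mono}
 \ip{e_m(x)-e_m(x')}{x-x'}\ge0 .
\end{equation}
We claim that the translated cells $K_m(x)+e_m(x)$, $x\in\cA_m$, are
disjoint up to null sets. Suppose that $x\ne x'$ and
$s+e_m(x)=s'+e_m(x')$, with $s\in K_m(x)$ and $s'\in K_m(x')$. By
\eqref{eq:mono}, $\ip{s-s'}{x-x'}\le0$. By the definition of the cells,
\[
 \ip s{x-x'}\ge c(x)-c(x')\ge\ip{s'}{x-x'} .
\]
So equality holds throughout, and $s$ lies in a fixed hyperplane. This
proves the claim.

Define $\varphi(s)=e_m(x)$ for $s\in K_m(x)$. By the formula for a
translate of Gaussian measure, and the claim,
\[
 \int\exp\bigl\{-\ip s{\varphi(s)}-\tfrac12\|\varphi(s)\|^2\bigr\}\,d\gamma(s)
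 =\sum_{x\in\cA_m}\gamma\bigl(K_m(x)+e_m(x)\bigr)\le1 .
\]
Given $J=m$, (T3) shows that $\varphi(Z)=e$ almost surely and that $Z$ has
density at most $1/w_m$. Jensen's inequality then gives
\[
 E\bigl[-\ip Ze-\tfrac12\|e\|^2\bigm|J=m\bigr]\le\log(1/w_m).
\]
Average over $m$. Since $e$ is a function of $U$, \eqref{eq:xi} and
\eqref{eq:obtuse} give $-E\ip Ze=-E\ip\xi e\ge E\|e\|^2$. Therefore
$\tfrac12E\|e\|^2\le H(J)$.
\end{proof}

\subsection{An Information Bound}

We write $\cI(\cdot\,;\cdot)$ for mutual information.

\begin{lemma}\label{lem:info}
Let $Y$ be conditionally independent of $Z$ given $U$. For any function
$\hat\xi$ of $Y$,
\[
 S\le2\,\cI(U;Y)+E\|\xi-\hat\xi\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:xi}, $E[\xi\mid Y]=E[Z\mid Y]$. Hence
\[
 S=E\|E[Z\mid Y]\|^2+E\|\xi-E[\xi\mid Y]\|^2 .
\]
The second term is at most $E\|\xi-\hat\xi\|^2$. Applying (G1) to the law
of $Z$ given $Y$ bounds the first term by $2\cI(Z;Y)$. This is at most
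$2\cI(U;Y)$, by data processing.
\end{proof}

\subsection{An Auxiliary Experiment}\label{sec:aux}

We could estimate $v=a-b$ from noisy copies of $a$ and $b$. But if
$\Theta_J$ is large, these would reveal too much about $U$. Instead we
observe the midpoints between $a$, $b$ and a common random point of
$\Theta_J$. The random point masks the location of the pair and leaves
their difference visible.

For a bounded random vector $W$, write $\cI_W(t)=\cI(W;\sqrt t\,W+z)$ with
independent $z\sim\gamma$. Let $\mmse_W(t)$ be the Bayes risk for
estimating $W$ from $\sqrt t\,W+z$.

\begin{lemma}\label{lem:cap}
If $W$ is bounded and takes values in $\Theta_m$, then
\[
 \cI_W(2)-\cI_W(1/2)\le0.85\,R_m .
\]
\end{lemma}

\begin{proof}
A Bayes risk is at most the minimax risk, so for $t\ge1$ we have
$\mmse_W(t)\le\mmse_W(1)\le R_m$. For $t<1$, fix $x_0\in\Theta_m$. By
convexity, $W'=x_0+\sqrt t\,(W-x_0)$ takes values in $\Theta_m$. Hence
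$\mmse_W(t)=\mmse_{W'}(1)/t\le R_m/t$. By (G3), the difference to be
bounded is
\[
 \tfrac12\int_{1/2}^2\mmse_W(t)\,dt\le\tfrac12(\log2+1)R_m\le0.85\,R_m .
 \qedhere
\]
\end{proof}

Let $C_m$ be the convex hull of the finitely many values taken by $a$ and
$b$ on $\{J=m\}$. It is a compact convex subset of $\Theta_m$. Let
$\Gamma_m<\infty$ be the supremum of $\cI_W(1/2)$ over random vectors $W$
with values in $C_m$.

Fix $\epsilon>0$. Given $J=m$, draw $\kappa\in C_m$ independently of
$(U,Z)$, from a law with $\cI_\kappa(1/2)\ge\Gamma_m-\epsilon$. With fresh
independent $z_1,z_2\sim\gamma$, put
\[
 Y_1=\frac{a+\kappa}2+z_1,\qquad Y_2=\frac{b+\kappa}2+z_2,\qquad
 Y=(J,Y_1,Y_2).
\]
This $Y$ is conditionally independent of $Z$ given $U$.

\begin{lemma}\label{lem:aux}
\textup{(a)} Some function $\hat v$ of $Y$ satisfies
$E\|v-\hat v\|^2\le16\,ER_J$.

\noindent\textup{(b)} $\cI(U;Y)\le H(J)+0.85\,ER_J+S/16+\epsilon$.
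\end{lemma}

\begin{proof}
(a) Given $J=m$, both midpoints lie in $\Theta_m$. The posterior mean of
the first given $Y_1$, and of the second given $Y_2$, therefore each have
mean squared error at most $R_m$. Now $v$ is twice the difference of the
midpoints. Let $\hat v$ be twice the difference of the posterior means,
and use the triangle inequality in $L^2$.

(b) We have $\cI(U;Y)=H(J)+\cI(U;Y_1,Y_2\mid J)$. Condition on $J=m$, and
rotate the observations:
\[
 Y_+=\frac{Y_1+Y_2}{\sqrt2}=\sqrt2\,W+z_+,\qquad
 Y_-=\frac{Y_1-Y_2}{\sqrt2}=\frac v{2\sqrt2}+z_- .
\]
Here $W=(a+b)/4+\kappa/2\in C_m$, and $z_+,z_-$ are independent with law
$\gamma$. Since $Y_-$ does not involve $\kappa$, the two observations are
conditionally independent given $U$. So
\[
 \cI(U;Y_+,Y_-)\le\cI(U;Y_+)+\cI(U;Y_-).
\]

By (G3), $\cI(U;Y_-)\le E[\|v\|^2\mid J=m]/16$. Given $U$, the observation
$Y_+$ is a known translate of $\kappa/\sqrt2+z_+$. The chain rule and
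Lemma~\ref{lem:cap} therefore give
\begin{align*}
 \cI(U;Y_+)&=\cI(U,\kappa;Y_+)-\cI(\kappa;Y_+\mid U)
 =\cI_W(2)-\cI_\kappa(1/2)\\
 &\le\cI_W(1/2)+0.85R_m-\Gamma_m+\epsilon\le0.85R_m+\epsilon .
\end{align*}
Average over $m$, and recall from \eqref{eq:obtuse} that $E\|v\|^2\le S$.
\end{proof}

\subsection{Conclusion}

Take $\hat\xi=\hat v$. Since $\xi=v-e$, Lemmas~\ref{lem:drift}
and~\ref{lem:aux}(a) give
\[
 E\|\xi-\hat\xi\|^2\le\tfrac54E\|v-\hat v\|^2+5E\|e\|^2
 \le20\,ER_J+10\,H(J).
\]
Insert this and Lemma~\ref{lem:aux}(b) into Lemma~\ref{lem:info}:
\[
 S\le21.7\,ER_J+12\,H(J)+S/8+2\epsilon .
\]
The quantity $S$ is finite and does not depend on $\epsilon$. Hence
\[
 S\le\tfrac87\{21.7\,ER_J+12\,H(J)\}\le25\,ER_J+14\,H(J).
\]
This proves Proposition~\ref{prop:convex}. \qed

\section{Proof of the Lower Bound}\label{sec:lower}

We prove Proposition~\ref{prop:cone}.

\subsection{The Minimax Risk of the Cone}

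Use the estimator $\hat\mu_i=\sgn(y_i)\,2^{i-n}|y_n|$. For $\mu\in\Theta$,
\[
 |\hat\mu_i-\mu_i|\le2^{i-n}|z_n|+2|\mu_i|\,1\{\sgn y_i\ne\sgn\mu_i\}.
\]
Put $x_i=\mu_i^2=t^24^i$. Since $\tilde\Phi(u)\le\frac12e^{-u^2/2}$ for
$u\ge0$, the risk is at most
\[
 \tfrac83+4\sum_ix_ie^{-x_i/2}.
\]
The terms of the sum with $x_i\le1$ total at most $4/3$. For the others
use $xe^{-x/2}\le16e^{-2}/x$; they total at most $2.9$. So the risk is
less than $20$.

\subsection{The Risk of Convex Penalties}

We use only that $f=f_g$ is $1$-Lipschitz. Let $\mu_i=\epsilon_it2^i$,
with independent uniform signs $\epsilon_i$. Fix $i$, and let
$(\mu',z',y')$ be obtained from $(\mu,z,y)$ by changing the sign of the
$i$th coordinates. The two triples have the same law.

On the event $A=\{-|\mu_i|\le\epsilon_iz_i<0\}$ we have
$\|y-y'\|=2(|\mu_i|-|z_i|)$. The errors $\Delta=f_i(y)-\mu_i$ and
$\Delta'=f_i(y')-\mu_i'$ then satisfy
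\[
 \epsilon_i(\Delta-\Delta')\le\|y-y'\|-2|\mu_i|=-2|z_i| ,
\]
so that $\Delta^2+\Delta'^2\ge2z_i^2$ on $A$. Hence
$E\Delta^2\ge E[z_i^2;A]$, which tends to $1/2$ as $t\to\infty$. Sum over
$i$. \qed

\section{Facts about Gaussian Measure}\label{sec:gauss}

This appendix states the published results used above. They hold in every
finite dimension $d$. We write $W_2$ for the quadratic Wasserstein
distance and $\KL$ for relative entropy.

\begin{description}
\item{(G1)} \citep{talagrand}. For every law $Q$ on $\R^d$,
\[
 W_2^2(Q,\gamma)\le2\KL(Q\|\gamma).
\]
Consequently the mean of $Q$ has squared norm at most
$2\KL(Q\|\gamma)$, and
$(\int\|s\|^2dQ)^{1/2}\le\sqrt d+\sqrt{2\KL(Q\|\gamma)}$.

\item{(G2)} \citep{caffarelli,fgp}. Let $Q$ have a log-concave density
with respect to $\gamma$; for example, let $Q$ be $\gamma$ conditioned on
a convex set of positive measure. Then $Q$ is the image of $\gamma$ under
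a $1$-Lipschitz map which is the gradient of a convex function.

\item{(G3)} \citep{gsv}. For a bounded random vector $W$, in the notation
of Section~\ref{sec:aux}, the function $\mmse_W$ is nonincreasing and
\[
 \cI_W(t)=\tfrac12\int_0^t\mmse_W(u)\,du .
\]
In particular $\cI_W(t)\le\tfrac t2E\|W\|^2$.
\end{description}

\end{document}
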